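\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}

\title{A polynomial lower bound on the Shannon capacities of complements of odd cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the complement of the $(2n+1)$-cycle has Shannon capacity at least $2+n^{-O(1)}$. This improves Zhu's bound of $2+\exp(-\exp(O((\log n)^2)))$ and matches Lov\'asz's upper bound of $2+O(n^{-2})$ up to the constant in the exponent. We also show that the answer to the Erd\H{o}s--Graham problem on the shortest monochromatic odd cycle in a $k$-edge-coloring of $K_{2^k+1}$ lies between $\Omega(k^{1/9})$ and $O(k^3)$.
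\end{abstract}
\maketitle

\section{Introduction}
Write $\alpha(G)$ for the independence number of a graph $G$ and $G^{\boxtimes k}$ for its $k$th strong power. The Shannon capacity of $G$ is $\Theta(G)=\sup_{k\ge1}\alpha(G^{\boxtimes k})^{1/k}$. For the complement $\bar C_{2n+1}$ of an odd cycle, its value is unknown for every $n\ge3$. As pointed out in \cite{Z}, these graphs govern how closely a capacity can approach $2$ from above: if $G$ has at most $2n+2$ vertices, then either $\bar G$ is bipartite and $\Theta(G)\le2$, or $\Theta(G)\ge\Theta(\bar C_{2n+1})$.

Bohman and Holzman \cite{BH} proved that $\Theta(\bar C_{2n+1})>2$ by finding an independent set of size $2^k+1$ in the $k$th power for $k=2^{n-1}$. Zhu \cite{Z}, using a construction equivalent to one of Day and Johnson \cite{DJ}, lowered $k$ to the number $r_n=\exp(O((\log n)^2))$ of partitions of $2(n-1)$ into powers of $2$. Together with Lov\'asz's theta function \cite{L}, this gives
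\[2+\Omega(2^{-r_n}/r_n)\le\Theta(\bar C_{2n+1})\le\vartheta(\bar C_{2n+1})=2+\Bigl(\frac{\pi^2}{8}+o(1)\Bigr)n^{-2}.\]
To our knowledge these were the best bounds available; the recent advances \cite{IRCR,BPZ26} concern short odd cycles and not their complements.

Our main result is the following.
\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that for every $n\ge2$, some positive integer $k\le n^C$ satisfies $\alpha(\bar C_{2n+1}^{\boxtimes k})\ge\frac43\cdot2^k$. Consequently, $\Theta(\bar C_{2n+1})\ge2+\frac12n^{-C}$.
\end{thm}
Thus $\log(\Theta(\bar C_{2n+1})-2)$ is determined up to a constant factor. Our value of $C$ is effective but very large, so we obtain nothing new for small $n$. For the problem of exceeding $2^k$ by just one, we get an explicit exponent, and we show that polynomial dimension is necessary.
\begin{thm}\label{thm:dim}
Let $k_n$ be the least $k$ with $\alpha(\bar C_{2n+1}^{\boxtimes k})\ge2^k+1$. Then $k_n>n/9$ and $k_n=O(n^9)$.
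\end{thm}

\subsection*{Connection with a Ramsey problem of Erd\H{o}s and Graham}
Let $L(k)$ be the least integer such that every $k$-edge-coloring of $K_{2^k+1}$ has a monochromatic odd cycle of length at most $L(k)$. Erd\H{o}s and Graham \cite{EG} asked how fast $L(k)$ grows. Day and Johnson \cite{DJ} proved that $L(k)\ge2^{\Omega(\sqrt{\log k})}$, and Janzer and Yip \cite{JY}, improving on Gir\~ao and Hunter \cite{GH}, proved that $L(k)=O(k^{3/2}2^{k/2})$. See \cite{LX} for a recent account and a generalization.

An independent set in $\bar C_{2n+1}^{\boxtimes k}$ yields a $k$-edge-coloring of a complete graph with no monochromatic odd cycle shorter than $2n+1$, so Theorem~\ref{thm:dim} bounds $L(k)$ from below. Moreover, our proof that $k_n>n/9$ can be adapted to arbitrary graphs without short odd cycles. This shows that $L(k)$ grows polynomially.
\begin{thm}\label{thm:eg}
We have $L(k)=\Omega(k^{1/9})$ and $L(k)\le32k(k+1)^2+1$.
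\end{thm}
Theorem~\ref{thm:dim} is proved in Section~\ref{sec:dim} and Theorem~\ref{thm:eg} in the appendix.

We do not determine the correct exponent in any of these results. In particular, the following remains open.
\begin{ques}
Is $\Theta(\bar C_{2n+1})=2+\Omega(n^{-2})$?
\end{ques}
Lov\'asz's bound forces $k=\Omega(n^2)$ in Theorem~\ref{thm:main}. The first round of our construction uses $O(n^2)$ coordinates, but each of the $O(\log n)$ later rounds loses a constant factor.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}
Fix $n$ and take $\Z_{2n+1}=\Z/(2n+1)\Z$ as the vertex set of $\bar C_{2n+1}$. Call two words $x,y\in\Z_{2n+1}^k$ \emph{separated} if $x_i-y_i=\pm1$ for some $i$. The independent sets of $\bar C_{2n+1}^{\boxtimes k}$ are exactly the sets of pairwise separated words. A \emph{half-integer} is an element of $\Z+\frac12$. For $a>0$ we write $\cl_a(x)=\max(-a,\min(x,a))$.

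\begin{defn}
A \emph{switch} of dimension $k$ consists of a set $Z$ of $2^k$ \emph{states}, a \emph{score} $s\colon Z\to\Z+\frac12$, and a word $w(t,z)\in\Z_{2n+1}^k$ for each \emph{input} $t\in\R$ and each state $z$. We give $Z$ the uniform probability measure, and require that $s$ and $-s$ have the same distribution and that
\begin{equation}\label{eq:sw}
z\ne z'\ \text{ and }\ |t-t'|\le|s(z)-s(z')|\quad\Longrightarrow\quad w(t,z)\text{ and }w(t',z')\text{ are separated.}
\end{equation}
Let $\sigma(z)\in\{\pm1\}$ be the sign of $s(z)$. For $X>0$, the switch \emph{reverses at $X$ with defect $\delta$} if there are \emph{bad sets} $B^+,B^-\subseteq Z$ with $\PP(B^+)+\PP(B^-)\le\delta$ such that $w(t,z)$ and $w(t',z')$ are separated whenever
\[t\ge X,\qquad t'\le-X,\qquad z\notin B^+,\qquad z'\notin B^-,\qquad\sigma(z)=\sigma(z').\]
\end{defn}
By \eqref{eq:sw}, distinct states at the same input always give separated words. Reversal persists if $X$ or $\delta$ is increased. If $\mu$ is a positive half-integer, then replacing $s$ by $\cl_\mu(s)$ gives a switch with the same words and signs, which we call the \emph{truncation} at $\mu$.

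\begin{prop}\label{prop:final}
If a switch of dimension $k$ reverses at $1$ with defect $\frac16$, then $\alpha(\bar C_{2n+1}^{\boxtimes k})\ge\frac43\cdot2^k$.
\end{prop}
\begin{proof}
Consider the three families
\[\{w(1,z):\sigma(z)=1,\ z\notin B^+\},\quad\{w(0,z):\sigma(z)=-1\},\quad\{w(-1,z):\sigma(z)=1,\ z\notin B^-\}.\]
Scores of opposite signs differ by at least $1$, so \eqref{eq:sw} separates words within a family and words in consecutive families. Reversal separates the first family from the third. In total there are at least $(\frac32-\frac16)2^k$ words.
\end{proof}

The cycle itself provides a starting point, which we call the \emph{basic switch}.
\begin{prop}\label{prop:base}
There is a switch of dimension $1$ that reverses at $n+\frac12$ with defect $0$.
\end{prop}
\begin{proof}
Let $Z=\{\pm1\}$ and $s(z)=z/2$. With $u=\cl_{n+1/2}(t)$, let $w(t,1)$ and $w(t,-1)$ be the even and the odd integer in $(u-1,u+1]$, reduced modulo $2n+1$. If $|t-t'|\le1$, the integers defining $w(t,1)$ and $w(t',-1)$ differ by an odd number less than $3$, which proves \eqref{eq:sw}. Since translation by $2n+1$ changes parity,
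\begin{equation}\label{eq:base}
w(t,z)=w(t',-z)\qquad\text{whenever }t\ge n+\tfrac12\text{ and }t'\le-n-\tfrac12,
\end{equation}
and this word is separated from $w(t',z)$.
\end{proof}

It remains to bring the point of reversal from $n+\frac12$ down to $1$. We use three operations. The \emph{sum} makes scores large. The \emph{gearing} uses large scores to reduce $X$, at the price of a defect above $\frac12$. The \emph{product} makes the defect small again. In each operation, a state is a tuple of states of given switches, and the word is the concatenation of their words, which we call \emph{blocks}. Thus dimensions add, and we need only specify the score and the input passed to each block.

For odd $R$, the \emph{sum} of $R$ copies of a switch has states $z=(z_1,\dots,z_R)$ and score $s(z)=\sum_i s(z_i)$. On input $t$, its $i$th block receives the input
\[t+\sum_{j<i}s(z_j)-\sum_{j>i}s(z_j).\]
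\begin{prop}\label{prop:sum}
The sum is a switch.
\end{prop}
\begin{proof}
The score is a symmetrically distributed half-integer. Suppose $z\ne z'$ and $|t-t'|\le|s(z)-s(z')|$. Put $a_j=s(z_j)-s(z_j')$ and
\[u_i=t-t'+\sum_{j\le i}a_j-\sum_{j>i}a_j\qquad(0\le i\le R).\]
In the $i$th block the inputs differ by $(u_i+u_{i-1})/2$ and the scores by $(u_i-u_{i-1})/2$. So the $i$th blocks are separated if $z_i\ne z_i'$ and $u_{i-1}u_i\le0$. Suppose there is no such $i$. Then $u_{i-1}u_i>0$ whenever $z_i\neq z_i'$, which happens at least once, and $u_{i-1}=u_i$ otherwise. Hence all the $u_i$ are nonzero and have the same sign. This contradicts $u_0u_R=(t-t')^2-(s(z)-s(z'))^2\le0$.
\end{proof}

\begin{prop}\label{prop:sumest}
Suppose a switch reverses at $X$ with defect $\delta$, and $\PP(|s|<\mu)\le10^{-6}$ for a positive half-integer $\mu$. Let $R\ge10^5$ be odd with $R\delta\le\frac1{50}$, and put $D=\mu\sqrt R$. Then the sum of $R$ copies of the truncation at $\mu$ reverses at $X+30D$ with defect $\frac1{10}$, and its score satisfies
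\begin{equation}\label{eq:anti}
\PP(|s|\le u)\le(u+3\mu)/D\qquad\text{for all }u\ge0.
\end{equation}
\end{prop}
\begin{proof}
The truncated scores $s(z_i)$ are independent, symmetric and bounded by $\mu$ in absolute value. Their variance $v$ is at least $(1-10^{-6})\mu^2$, and their third absolute moment is at most $\mu v$. By the Berry--Esseen theorem, which holds with constant $1$, the distribution function of $s/\sqrt{Rv}$ is within $\mu/\sqrt{Rv}$ of the standard normal one. Thus $\PP(|s|\le u)\le2u/\sqrt{2\pi Rv}+2\mu/\sqrt{Rv}$, which gives \eqref{eq:anti}.

Let $S_i=\sum_{j\le i}s(z_j)$ and $T=\mu\sum_j\sigma(z_j)$. Call $z$ \emph{typical} if
\[\max_i|S_i|\le10D,\qquad|S_R|>D/100,\qquad|S_R-T|\le D/100.\]
The first condition fails with probability at most $0.01$ by Kolmogorov's inequality, and the second with probability at most $0.02$ by \eqref{eq:anti}. The third fails with probability at most $0.01$ by Chebyshev's inequality, since $S_R-T$ has mean $0$ and variance at most $10^{-6}D^2$. Let the new bad sets consist of the states that are not typical or have some $z_i\in B^\pm$, respectively. Their probabilities total at most $0.08+R\delta\le\frac1{10}$.

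Take $t\ge X+30D$ and $t'\le-X-30D$, and states $z,z'$ of equal sign outside the respective bad sets. The $i$th block of $w(t,z)$ receives $t+S_{i-1}+S_i-S_R\ge X$. Likewise each block of $w(t',z')$ receives at most $-X$. For a typical state, $S_R$ and $T$ have the same sign, so $\sigma(z)$ is the majority of the $\sigma(z_i)$. Hence $\sigma(z_i)=\sigma(z_i')$ for some $i$, and the $i$th blocks are separated.
\end{proof}

The next operation is modeled on the $(n;n+1,2n)$-expansion of \cite{Z} (see also \cite{DJ}), in which an auxiliary coordinate runs at a higher speed and shifts the main coordinate by a bounded amount. The new feature is that \eqref{eq:sw} allows the shift to be large.

Given switches $M$ and $A$, the \emph{gearing} of $M$ by $A$ has states $z=(z_M,z_A)$ and score $s(z)=\lfloor s_M(z_M)/2\rfloor+\frac12$. On input $t$, its two blocks receive
\[t_M=t+s_A(z_A)\qquad\text{and}\qquad t_A=\frac{4t-s_A(z_A)}3.\]
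On half-integers, the map $x\mapsto\lfloor x/2\rfloor+\frac12$ is odd and preserves signs. It also satisfies $|\lfloor x/2\rfloor+\frac12|\ge|x|/3$.
\begin{prop}\label{prop:gear}
The gearing is a switch.
\end{prop}
\begin{proof}
Only \eqref{eq:sw} needs proof. Let $z\ne z'$, let $d=|s(z)-s(z')|$, and assume without loss of generality that $\tau=t-t'$ lies in $[0,d]$. Put $a=s_A(z_A)-s_A(z_A')$, and note that $a$ and $d$ are integers. We assume that the $A$-blocks are not separated and show that the $M$-blocks are.

If $\tau=0$, the $A$-inputs differ by $|a|/3\le|a|$, so $z_A=z_A'$. Then $z_M\ne z_M'$ and the $M$-inputs agree, as required.

If $\tau>0$, then $d\ge1$, and we claim that $-2\tau<a<\tau$. This is clear for $a=0$. For $a\neq0$, condition \eqref{eq:sw} for $A$ forces $|4\tau-a|>3|a|$, which upon squaring becomes $(2\tau+a)(\tau-a)>0$. This proves the claim. In particular $a\le d-1$, so the difference $\tau+a$ of the $M$-inputs satisfies $-d<\tau+a\le2d-1$. On the other hand, the $M$-scores differ by an integer greater than $2(d-1)$, hence by at least $2d-1\ge d$. So \eqref{eq:sw} for $M$ applies.
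\end{proof}

\begin{prop}\label{prop:gearest}
Suppose that $M$ and $A$ reverse at $X_M$ and $X_A$, each with defect $\frac1{10}$, and that $\PP(|s_A|<\nu)\le\frac1{20}$ for a positive half-integer $\nu$. Then the gearing of $M$ by the truncation of $A$ at $\nu$ reverses with defect $\frac45$ at
\[X=\max\Bigl(X_M-\nu,\ \frac{3X_A+\nu}4\Bigr).\]
\end{prop}
\begin{proof}
Let $s_A$ now denote the truncated score. Put $z$ in $B^+$ if $z_M\in B_M^+$, $z_A\in B_A^+$, or $s_A(z_A)\ne\nu$. Put $z$ in $B^-$ if $z_M\in B_M^-$, $z_A\in B_A^-$, or $|s_A(z_A)|\ne\nu$. The two probabilities total at most $\frac1{10}+\frac1{10}+\frac12+\frac2{20}=\frac45$.

Take $t\ge X$, $t'\le-X$, $z\notin B^+$ and $z'\notin B^-$ with $\sigma(z)=\sigma(z')$. Then $t_A\ge X_A$ and $t_A'\le-X_A$. If $s_A(z_A')=\nu$, the $A$-blocks are therefore separated. Otherwise $s_A(z_A')=-\nu$, so $t_M\ge X_M$ and $t_M'\le-X_M$, and the $M$-blocks are separated.
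\end{proof}

The last operation resembles the wiring used by Brunner and Skrzypczyk \cite{BS} to distill nonlocal correlations. Given a switch that reverses at $X$, the \emph{product} of $r$ copies has states $z=(z_1,\dots,z_r)$. Write $e_i=\sigma(z_1)\cdots\sigma(z_{i-1})$ for $1\le i\le r+1$, so that $e_1=1$. On input $t$, the $i$th block receives $e_i\cl_X(t)$, and the score is
\[s(z)=e_{r+1}\min_i|s(z_i)|.\]
\begin{prop}\label{prop:prod}
If a switch reverses at $X$ with defect $\frac45$, then the product of $r$ copies is a switch that reverses at $X$ with defect $2e^{-r/200}$.
\end{prop}
\begin{proof}
The score is a symmetrically distributed half-integer. To check \eqref{eq:sw}, let $z\ne z'$ and $|t-t'|\le|s(z)-s(z')|$, and define $e_i'$ from $z'$. If $\sigma(z_i)\ne\sigma(z_i')$ for some $i$, take the first such $i$. Then $e_i=e_i'$ and
\[|s(z_i)-s(z_i')|=|s(z_i)|+|s(z_i')|\ge|s(z)|+|s(z')|\ge|t-t'|.\]
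Otherwise $e_i=e_i'$ for all $i$, and we take an index with $z_i\ne z_i'$ that maximizes $|s(z_i)-s(z_i')|$. This maximum is at least $|s(z)-s(z')|\ge|t-t'|$. In both cases the inputs of the $i$th blocks differ by at most $|t-t'|$, so these blocks are separated.

For reversal, identify the superscripts $\pm$ with $\pm1$ and define
\[\xi^\pm(z)=\sum_{i=1}^r\bigl(\mathbf 1[z_i\in B^{\pm e_i}]-\PP(B^{\pm e_i})\bigr).\]
Since $e_i$ depends only on $z_1,\dots,z_{i-1}$, the summands are martingale differences bounded by $1$. By Azuma's inequality, each of the new bad sets $\{\xi^\pm\ge r/10\}$ has probability at most $e^{-r/200}$.

Suppose that $t\ge X$, $t'\le-X$ and $\sigma(z)=\sigma(z')$, but $w(t,z)$ and $w(t',z')$ are not separated. Their $i$th blocks receive $e_iX$ and $-e_i'X$. If $e_i\ne e_i'$, these inputs coincide, so $z_i=z_i'$ and $e_{i+1}\ne e_{i+1}'$. By induction $e_{r+1}\ne e_{r+1}'$, contrary to $\sigma(z)=\sigma(z')$. Hence $e_i=e_i'$ for all $i\le r+1$. So in every block the signs agree and the inputs are opposite, which forces $z_i\in B^{e_i}$ or $z_i'\in B^{-e_i}$. Summing over $i$ gives $\xi^+(z)+\xi^-(z')\ge r(1-\frac45)$, so $z$ or $z'$ lies in its bad set.
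\end{proof}

We now combine the three operations. From here on let $r=10^{14}$; we have not tried to optimize the constants.
\begin{prop}\label{prop:step}
Suppose a switch of dimension $k$ reverses at $X$ with defect $(\mu/X)^2$, where $\mu\le X/r^2$ is a positive half-integer with $\PP(|s|<\mu)\le10^{-6}$. Then there is a switch of dimension at most $r(X/\mu)^2k$ that reverses at $(1-10^{-5})X$ with defect $2e^{-r/200}$ and satisfies $\PP(|s|<X/r^2)\le10^{-6}$.
\end{prop}
\begin{proof}
Since $X/\mu\ge r^2$ and $X\ge r^2/2$, we can choose odd integers $R_A,R_M\ge10^5$ and a half-integer $\nu$ with
\[\frac X{300}\le\mu\sqrt{R_A}\le\frac X{200},\qquad\frac X{2\cdot10^6}\le\mu\sqrt{R_M}\le\frac X{10^6},\qquad\frac X{10^4}\le\nu\le\frac{1.2X}{10^4}.\]
Both $R_A$ and $R_M$ are at most $(X/\mu)^2/40000$, so Proposition~\ref{prop:sumest} applies to each. It gives switches $A$ and $M$ that reverse with defect $\frac1{10}$ at $1.15X$ and $(1+3\cdot10^{-5})X$, respectively. By \eqref{eq:anti},
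\[\PP(|s_A|<\nu)\le0.036+\frac{900}{r^2}\le\frac1{20}\qquad\text{and}\qquad\PP\Bigl(|s_M|\le\frac{3X}{r^2}\Bigr)\le\frac{1.2\cdot10^7}{r^2}.\]
Proposition~\ref{prop:gearest} now gives a switch that reverses with defect $\frac45$ at
\[\max\Bigl((1+3\cdot10^{-5})X-\nu,\ \frac{3.45X+\nu}4\Bigr)\le(1-10^{-5})X.\]
Its score satisfies $|s|\ge|s_M|/3$, so $\PP(|s|<X/r^2)\le1.2\cdot10^7/r^2$. Take the product of $r$ copies. Its dimension is $r(R_A+R_M)k\le r(X/\mu)^2k$, and Proposition~\ref{prop:prod} gives the claimed reversal. By a union bound, its score satisfies $\PP(|s|<X/r^2)\le1.2\cdot10^7/r\le10^{-6}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Begin with the basic switch and $X=n+\frac12$. As long as $X\ge r^2$, apply Proposition~\ref{prop:step} and replace $X$ by $(1-10^{-5})X$.

In the first round we use $\mu=\frac12$, and the dimension becomes at most $r(2n+1)^2$. In each later round we let $\mu$ be the largest half-integer not exceeding $X/r^2$, so that $\mu\ge X/(3r^2)$. The preceding round guarantees that $\PP(|s|<\mu)\le10^{-6}$ and that the defect is at most $2e^{-r/200}\le1/(9r^4)\le(\mu/X)^2$. So the hypotheses hold, and the dimension grows by a factor of at most $9r^5$. After $O(\log n)$ rounds (possibly none), we have a switch of dimension $n^{O(1)}$ that reverses at some $X<r^2$ with defect $\frac1{10}$.

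Now, as long as $X>1$, apply Proposition~\ref{prop:gearest} with $\nu=\frac12$ and with both $M$ and $A$ equal to the current switch, and then apply Proposition~\ref{prop:prod}. This multiplies the dimension by $2r$, keeps the defect below $\frac1{10}$, and replaces $X$ by $\max(X-\frac12,\frac34X+\frac18)\le X-\frac18$. After at most $8r^2$ repetitions we have a switch that reverses at $1$ with defect $\frac1{10}$. Since $n\ge2$, its dimension $k$ is at most $n^C$ for an absolute constant $C$. Proposition~\ref{prop:final} gives $\alpha(\bar C_{2n+1}^{\boxtimes k})\ge\frac43\cdot2^k$, and therefore $\Theta(\bar C_{2n+1})\ge2(4/3)^{1/k}\ge2+1/(2k)$.
\end{proof}

\section{Further Results Concerning the Dimension}\label{sec:dim}
Here we prove Theorem~\ref{thm:dim}. To gain a single word, it is enough to follow two states through the constructions of Section~\ref{sec:main}, and no probabilistic estimates are needed.
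\begin{prop}\label{prop:upper}
We have $k_n=O(n^\beta)$, where $\beta=\log3/\log(8/7)<8.3$.
\end{prop}
\begin{proof}
Say that a switch \emph{closes at $(Y,\mu)$} if it has states $z^+,z^-$ with $s(z^\pm)=\pm\mu$ such that $w(t,z^+)=w(-t,z^-)$ for all $t\ge Y+\mu$. Define
\[Y_0=n,\qquad d_j=\lfloor Y_j/8\rfloor,\qquad Y_{j+1}=\max\bigl(Y_j-d_j-\tfrac12,\ \tfrac34Y_j+d_j\bigr).\]
We claim that for every $j\ge0$ and every positive half-integer $\mu$, some switch of dimension at most $2\cdot3^j(\mu+Y_j)$ closes at $(Y_j,\mu)$.

For $j=0$, take the sum of $2\mu$ basic switches and $z^\pm=\pm(1,\dots,1)$. If $t\ge n+\mu$, each block of $w(t,z^+)$ receives at least $t-\mu+\frac12\ge n+\frac12$. The corresponding block of $w(-t,z^-)$ receives the opposite input, so \eqref{eq:base} applies.

For the inductive step, let $M$ close at $(Y_j,2\mu-\frac12)$ and $A$ at $(Y_j,\mu+d_j)$. In the gearing of $M$ by $A$, the states $z^\pm=(z_M^\pm,z_A^\pm)$ have scores $\pm\mu$. If $t\ge Y_{j+1}+\mu$, the blocks of $w(t,z^+)$ receive
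\[t+\mu+d_j\ge Y_j+2\mu-\tfrac12\qquad\text{and}\qquad\frac{4t-\mu-d_j}3\ge Y_j+\mu+d_j,\]
and those of $w(-t,z^-)$ receive the opposite inputs. So the gearing closes at $(Y_{j+1},\mu)$. Since $Y_{j+1}\ge\frac34Y_j$, its dimension is at most $2\cdot3^j(3\mu+\frac{17}8Y_j)\le2\cdot3^{j+1}(\mu+Y_{j+1})$. This proves the claim.

We always have $Y_{j+1}-4\le\frac78(Y_j-4)$, and $Y_{j+1}\le0.9Y_j$ once $Y_j\le5$. So $Y_j\le\frac12$ for some $j=\log_{8/7}n+O(1)$, and some switch of dimension $k=O(n^\beta)$ closes at $(\frac12,\frac12)$. By \eqref{eq:sw}, the $2^k$ words in
\[\{w(1,z):\sigma(z)=-1\}\cup\{w(0,z):\sigma(z)=1\}\]
are pairwise separated. The word $w(1,z^+)$ is separated from the first family. It equals $w(-1,z^-)$, so it is also separated from the second.
\end{proof}

For the lower bound on $k_n$ we use a rank argument in the spirit of Haemers \cite{H}. The difference is that our vectors are only approximately orthogonal, with an error that factors through maps of small norm. Below, $\|\cdot\|$ is the operator norm.
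\begin{defn}
An \emph{$\eps$-representation} of a graph $H$ consists of a positive integer $d$, isometries $V_u\colon\CC^d\to\CC^{2d}$, and linear maps $A_u,B_u$ from $\CC^d$ to a common finite-dimensional Hilbert space, for $u\in V(H)$. We require that $\|A_u\|,\|B_u\|\le\sqrt\eps$ for all $u$, and that $V_u^*V_v=A_u^*B_v$ whenever $u$ and $v$ are adjacent.
\end{defn}
\begin{prop}\label{prop:rank}
If $K_N$ is the union of $k$ spanning subgraphs, each having an $\eps$-representation with $\eps\le1/(8k)$, then $N\le2^k$.
\end{prop}
\begin{proof}
Denote the $i$th representation by $d_i,V_{i,u},A_{i,u},B_{i,u}$. Put $d=d_1\cdots d_k$ and $P_{i,u}=V_{i,u}V_{i,u}^*$. For $J\subseteq\{1,\dots,k\}$, let $G_J$ be the $Nd\times Nd$ matrix whose $(u,v)$ block is
\[\bigotimes_{i\in J}A_{i,u}^*B_{i,v}\otimes\bigotimes_{i\notin J}V_{i,u}^*V_{i,v},\]
where the tensor factors are always arranged in the order of $i$. Then $G=G_\emptyset$ equals $U^*U$, where $U$ is the block row with blocks $\bigotimes_iV_{i,u}$. So $G$ has rank at most $2^kd$, and it suffices to prove that $G$ is invertible.

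In the positive semidefinite order, $\sum_u\bigotimes_iP_{i,u}=UU^*\preceq\|G\|I$. Each $P_{i,u}$ has half the trace of the identity, so taking the partial trace over the factors in $J$ gives
\[\sum_u\bigotimes_{i\notin J}P_{i,u}\preceq2^{|J|}\|G\|I.\]
Write $G_J=\mathcal A^*\mathcal B$, where $\mathcal A$ is the block row with blocks $\bigotimes_{i\in J}A_{i,u}\otimes\bigotimes_{i\notin J}V_{i,u}$ and $\mathcal B$ is defined likewise. Since $A_{i,u}A_{i,u}^*\preceq\eps I$, the last display gives $\mathcal A\mathcal A^*\preceq(2\eps)^{|J|}\|G\|I$, and the same holds for $\mathcal B$. Therefore
\[\|G_J\|\le(2\eps)^{|J|}\|G\|.\]

Now let $\Delta=\sum_J(-1)^{|J|}G_J$. Its $(u,v)$ block is $\bigotimes_i(V_{i,u}^*V_{i,v}-A_{i,u}^*B_{i,v})$. For $u\ne v$ this vanishes, because $uv$ is an edge of one of the subgraphs. For $u=v$ it is within $(1+\eps)^k-1$ of the identity. Setting $\theta=(1+2\eps)^k-1\le e^{1/4}-1<\frac13$, we obtain
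\[\|G-I\|\le\|\Delta-I\|+\sum_{J\ne\emptyset}\|G_J\|\le\theta+\theta\|G\|\le2\theta+\theta\|G-I\|.\]
Thus $\|G-I\|\le2\theta/(1-\theta)<1$, and $G$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
The upper bound is Proposition~\ref{prop:upper}. For the lower bound, let $\omega=e^{2\pi\mathrm in/(2n+1)}$ and $V_a=(1,\omega^a)^{\mathsf T}/\sqrt2$ for $a\in\Z_{2n+1}$. Then $|V_a^*V_{a\pm1}|=\sin\frac\pi{4n+2}$. Put $\eps=\sqrt2\sin\frac\pi{4n+2}<\frac9{8n}$. With $(\mathbf e_a)$ the standard basis of $\CC^{2n+1}$, set
\[A_a=\eps^{1/2}\mathbf e_a,\qquad B_b=\eps^{-1/2}\sum_{a=b\pm1}(V_a^*V_b)\,\mathbf e_a.\]
This is an $\eps$-representation of $C_{2n+1}$ with $d=1$.

Given $N$ pairwise separated words of length $k$, let $H_i$ join two of them when their $i$th coordinates differ by $\pm1$. These graphs cover $K_N$, and each inherits an $\eps$-representation through its coordinate. If $k\le n/9$, then $\eps\le1/(8k)$, so $N\le2^k$ by Proposition~\ref{prop:rank}.
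\end{proof}

\section*{Appendix. Proof of Theorem \ref{thm:eg}}
\subsection*{The lower bound}
Appending a coordinate with values in $\{0,1\}$ doubles a set of pairwise separated words. So for every $k\ge k_n$ there are $2^k+1$ pairwise separated words of length $k$. Color each pair by a coordinate in which it differs by $\pm1$. Every color class has a homomorphism to $C_{2n+1}$, so $L(k)\ge2n+1$. By Theorem~\ref{thm:dim}, we may take $n=\Omega(k^{1/9})$.

\subsection*{The upper bound}
Let $N=2^k+1$ and $g=32k(k+1)^2+1$. Let $H$ be an $N$-vertex graph with no odd cycle of length at most $g$. By Proposition~\ref{prop:rank}, it suffices to find an $\eps$-representation of $H$ with $\eps\le1/(8k)$. We may assume that $H$ has an edge. Put
\[\eta=(k+1)/g,\qquad\rho=2(k+1),\qquad\lambda=\rho\eta.\]

We use two known facts about $\vartheta=\vartheta(\bar H)\ge2$. First, Janzer and Yip \cite[Lemma 2.8]{JY} proved that if $g$ is odd and $H$ is an $N$-vertex graph with no odd cycle of length at most $g$, then $\vartheta\le2+\frac12((2N-2)^{1/g}-1)^2$. As $2^\eta\le1+\eta$, this gives $\vartheta\le2+\eta^2/2$. Second, there are unit vectors $f_u\in\R^N$ with $\langle f_u,f_v\rangle=-1/(\vartheta-1)$ for every edge $uv$ of $H$ \cite{KMS}. For every edge we then have $|f_u+f_v|^2=2(\vartheta-2)/(\vartheta-1)\le\eta^2$.

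Following Tsirelson \cite{T}, we turn these vectors into matrices. Take pairwise anticommuting traceless Hermitian matrices $\gamma_1,\dots,\gamma_N$ of some size $2d$ with $\gamma_j^2=I$, and let $F_u=\sum_j(f_u)_j\gamma_j$. Then $F_u$ is a traceless Hermitian involution, and $\|F_u+F_v\|=|f_u+f_v|$. Let $V_u$ be an isometry from $\CC^d$ onto the $1$-eigenspace of $F_u$, so that
\begin{equation}\label{eq:VF}
V_u^*V_v=\tfrac12V_u^*(F_u+F_v)V_v.
\end{equation}

To factor the right side, we use the random partition of Calinescu, Karloff and Rabani \cite{CKR}, analyzed as in \cite{MN}. Independently choose a uniform $\ell\in\{1,\dots,\rho\}$ and a uniform ordering of $V(H)$. Let $c(u)$ be the first vertex within distance $\ell$ of $u$. Call $u$ \emph{padded} if $c(v)=c(u)$ for every neighbor $v$ of $u$, and let $p_u$ be the probability of this event. The vertex $u$ is padded whenever the first vertex within distance $\ell+1$ of $u$ lies within distance $\ell-1$. So if $b_j$ is the number of vertices within distance $j$ of $u$, the AM--GM inequality gives
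\[p_u\ge\frac1\rho\sum_{\ell=1}^\rho\frac{b_{\ell-1}}{b_{\ell+1}}\ge\Bigl(\frac{b_0b_1}{b_\rho b_{\rho+1}}\Bigr)^{1/\rho}\ge N^{-2/\rho}\ge\frac12.\]

Define the random Hermitian matrix $Q_u=F_u-(-1)^{\dist(u,c(u))}F_{c(u)}$. Telescoping along a shortest path shows that $\|Q_u\|\le\lambda$. If $uv$ is an edge and $u$ is padded, then the distances from $u$ and $v$ to $c(u)=c(v)$ have opposite parities, since $H$ has no odd closed walk of length at most $2\rho+1\le g$. In this case $F_u+F_v=Q_u+Q_v$.

Finally, define maps from $\CC^d$ to the space of random vectors in $\CC^{2d}\oplus\CC^{2d}$, with the $L^2$ norm, by
\[A_ux=\frac{\mathbf 1[u\text{ padded}]}{2p_u}\bigl(\lambda^{-1/2}Q_uV_ux,\ \lambda^{1/2}V_ux\bigr),\qquad B_ux=\bigl(\lambda^{1/2}V_ux,\ \lambda^{-1/2}Q_uV_ux\bigr).\]
Both have norm at most $\sqrt{2\lambda}$. For every edge $uv$, equation \eqref{eq:VF} gives
\[A_u^*B_v=\mathbb E\Bigl[\frac{\mathbf 1[u\text{ padded}]}{2p_u}\,V_u^*(Q_u+Q_v)V_v\Bigr]=V_u^*V_v.\]
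So $H$ has an $\eps$-representation with $\eps=2\lambda=4(k+1)^2/g<1/(8k)$, as required. \qed

\begin{thebibliography}{99}
\bibitem{BH} T. Bohman and R. Holzman, \emph{A nontrivial lower bound on the Shannon capacities of the complements of odd cycles}, IEEE Trans. Inform. Theory \textbf{49} (2003), 721--722.
\bibitem{BS} N. Brunner and P. Skrzypczyk, \emph{Nonlocality distillation and postquantum theories with trivial communication complexity}, Phys. Rev. Lett. \textbf{102} (2009), 160403.
\bibitem{BPZ26} P. Buys, S. Polak, and J. Zuiddam, \emph{Lean-verified lower bounds for the Shannon capacity of odd cycles}, arXiv:2607.29681.
\bibitem{CKR} G. Calinescu, H. Karloff, and Y. Rabani, \emph{Approximation algorithms for the 0-extension problem}, SIAM J. Comput. \textbf{34} (2005), 358--372.
\bibitem{DJ} A. N. Day and J. R. Johnson, \emph{Multicolour Ramsey numbers of odd cycles}, J. Combin. Theory Ser. B \textbf{124} (2017), 56--63.
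\bibitem{EG} P. Erd\H{o}s and R. L. Graham, \emph{On partition theorems for finite graphs}, Infinite and Finite Sets, Colloq. Math. Soc. J\'anos Bolyai \textbf{10} (1975), 515--527.
\bibitem{GH} A. Gir\~ao and Z. Hunter, \emph{Monochromatic odd cycles in edge-coloured complete graphs}, arXiv:2412.07708.
\bibitem{H} W. Haemers, \emph{On some problems of Lov\'asz concerning the Shannon capacity of a graph}, IEEE Trans. Inform. Theory \textbf{25} (1979), 231--232.
\bibitem{IRCR} N. Itty, C. D. Rosin, C. Carstensen, and D. Reichman, \emph{Improved lower bounds for the Shannon capacity of odd cycles}, arXiv:2607.21517.
\bibitem{JY} O. Janzer and F. Yip, \emph{Short monochromatic odd cycles}, arXiv:2506.14910.
\bibitem{KMS} D. Karger, R. Motwani, and M. Sudan, \emph{Approximate graph coloring by semidefinite programming}, J. ACM \textbf{45} (1998), 246--265.
\bibitem{L} L. Lov\'asz, \emph{On the Shannon capacity of a graph}, IEEE Trans. Inform. Theory \textbf{25} (1979), 1--7.
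\bibitem{LX} S. Luo and Z. Xu, \emph{Generalized short monochromatic odd cycles}, arXiv:2609.17773.
\bibitem{MN} M. Mendel and A. Naor, \emph{Ramsey partitions and proximity data structures}, J. Eur. Math. Soc. \textbf{9} (2007), 253--275.
\bibitem{T} B. S. Tsirelson, \emph{Quantum analogues of the Bell inequalities. The case of two spatially separated domains}, J. Soviet Math. \textbf{36} (1987), 557--570.
\bibitem{Z} D. G. Zhu, \emph{An improved lower bound on the Shannon capacities of complements of odd cycles}, arXiv:2402.10025.
\end{thebibliography}
\end{document}
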